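\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teosin}{Theorem}
\newtheorem*{corsin}{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Ba}{\mathbf B}
\newcommand{\iso}{\mathrm{Isom}_{\C}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Gluing complex hyperbolic representations and convex cocompact groups without finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite hyperbolic group that acts faithfully and convex cocompactly on the infinite-dimensional complex hyperbolic space and has no non-trivial finite quotient, hence no non-trivial finite-dimensional linear representation. In particular, a hyperbolic group with the Haagerup property need not be residually finite. The main tool is a method for gluing hyperbolic representations after deforming their kernels.
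\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Gromov proposed in \cite{Gromov} to study groups of isometries of infinite-dimensional hyperbolic spaces. Many irreducible actions on these spaces are now known \cite{BIM,DP,MP,Xu}, and kernels have become the standard means of constructing and classifying them \cite{DS,Monod,MP2,RS}. In particular, Ruiz Stolowicz \cite{RS} deforms Kleinian groups by raising a kernel to a power, shows that convex-coboundedness is preserved, and gives conditions under which the new action is infinite-dimensional.

In these constructions of convex cocompact actions the action is new, but the group already acted convex cocompactly in finite dimension. This leaves a basic question: does infinite dimension produce any new convex cocompact \emph{group}? We answer it for the complex hyperbolic space (see Subsection~\ref{ss:proof}).

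\begin{teosin}
Let $A$ be a group with a convex cocompact representation in a real or complex hyperbolic space, of finite or infinite dimension, and let $\Delta$ be a finitely presented group. There are a non-elementary hyperbolic group $G$ and an epimorphism $G\to\Delta$ with the following properties.
\begin{enumerate}
\item $G$ has a faithful convex cocompact representation in $\iso(\Hy^\infty_\C)$.
\item $A$ is isomorphic to a quasiconvex subgroup of $G$.
\item Every homomorphism from $G$ to a finite group, or to $\mathrm{GL}_d(k)$ for any $d$ and any field $k$, factors through $\Delta$.
\end{enumerate}
\end{teosin}

The definitions are recalled in Subsection~\ref{ss:cc}. When $\Delta$ is trivial, $G$ has no non-trivial isometric action on any finite-dimensional hyperbolic space. This case also gives the following statement, in which hyperbolic representations do not appear.

\begin{corsin}
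There is an infinite hyperbolic group with the Haagerup property and without proper subgroups of finite index.
\end{corsin}

By Agol's theorem \cite{Agol}, a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is linear and residually finite. The Haagerup property amounts to a proper action on a space with measured walls \cite{CMV}. Thus neither conclusion survives the passage from cube complexes to measured walls.

Non-linear hyperbolic groups were obtained from superrigidity by M.~Kapovich \cite{Kap} and by Canary, Stover \& Tsouvalas \cite{CST}. These groups contain infinite Kazhdan groups, so they cannot act properly on $\Hy^\infty_\C$. A hyperbolic group that is not residually finite was recently constructed by OpenAI \cite{OAI}, and Sandhu \& Thom \cite{ST} built on that work to obtain a non-sofic CAT($-1$) group. To my knowledge, none of these is known to have the Haagerup property. The contribution of the present paper is to obtain such behaviour together with a convex cocompact action on $\Hy^\infty_\C$.

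The group $G$ is an iterated amalgam, and its action comes from a combination theorem (Theorem~\ref{combination}) in which hyperbolic spaces are glued orthogonally along subspaces. Gluing along points is due to Burger, Iozzi \& Monod \cite{BIM} for trees and to Monod \cite{Monod} for free products. For combination theorems in other settings, see \cite{BF,DK2,DT}. The difficulty here is that we have to glue a lattice $\Gamma<\mathrm{SU}(1,2)$ along a subgroup $K$ whose limit set spans all of $\Hy^2_\C$. We show that after Monod's deformation of the kernel this limit set spans a subspace far from all its translates, provided that $K$ is malnormal and the union of the compact curves of $K\backslash\Hy^2_\C$ embeds in $\Gamma\backslash\Hy^2_\C$ (Theorem~\ref{transversality}). The proof uses automorphic forms of negative weight.

The paper has three sections. The first fixes notation and recalls known facts. The second develops the gluing method. The third applies it to a triangle of totally geodesic curves in an arithmetic ball quotient. There, Galois conjugation of paths produces an involution that dies in every finite quotient of an amalgam, and further amalgams spread this to the whole group.

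Two questions are not settled here. Our groups have torsion, and I do not know a torsion-free example. They also contain cocompact lattices of $\mathrm{SU}(1,2)$, so by Delzant \& Py \cite{DP} they do not act convex cocompactly on $\Hy^\infty_\R$. I do not know whether the real hyperbolic space admits new convex cocompact groups in infinite dimension.

\section{Preliminaries}

Everything in this section is known. We follow the conventions of \cite{RS}; general references are \cite{BH,BIM,DSU}.

\subsection{Hyperbolic spaces}\label{ss:hyp}

Let $\mathcal H$ be a separable complex Hilbert space, and equip $L=\C\oplus\mathcal H$ with the form $B(a\oplus u,b\oplus v)=a\overline b-\langle u,v\rangle$. The associated \emph{hyperbolic space} $X$ is the set of $B$-positive lines. It is denoted $\Hy^n_\C$ or $\Hy^\infty_\C$, according to the dimension of $\mathcal H$. A lift $\tilde x$ of $x\in X$ is \emph{normalised} if $B(\tilde x,\tilde x)=1$, and for such lifts $\cosh d(x,y)=|B(\tilde x,\tilde y)|$. The space $X$ is complete and CAT($-1$). The map $z\mapsto[1\oplus z]$ is a homeomorphism from the closed unit ball of $\mathcal H$, with the norm topology, onto $X\cup\partial X$. Actions on real hyperbolic spaces will always be complexified.

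Each $x\in X$ determines a Hilbert norm $\|v\|_x^2=2|B(v,\tilde x)|^2-B(v,v)$ on $L$, and
\begin{equation}\label{norms}
|B(v,w)|\le\|v\|_x\|w\|_x,\qquad \|v\|_y\le e^{d(x,y)}\|v\|_x .
\end{equation}
A \emph{holomorphic isometry} is a map induced by a linear isomorphism preserving $B$. Those of $X$ form the group $\iso(X)$. We use two standard facts.
\begin{enumerate}
\item[(E)] Let $(v_i)$ and $(v_i')$ be families with dense span in $L$ and $L'$, containing a positive vector, with $B(v_i,v_j)=B(v_i',v_j')$. Then $v_i\mapsto v_i'$ extends to a linear isomorphism preserving $B$. Indeed, it preserves the Hilbert products based at corresponding points.
\item[(U)] If two linear isomorphisms preserving $B$ induce the same map on a subset of $X$ whose lifts have dense span, they differ by a scalar of modulus one. Indeed, two positive vectors are never orthogonal.
\end{enumerate}

A \emph{hyperbolic subspace} $Y\subset X$ is the set of positive lines in a closed complex subspace $L_Y$ that contains a positive vector. Then $L=L_Y\oplus L_Y^\perp$, and $B$ is negative definite on $L_Y^\perp$. The projection $P_Y:L\to L_Y$ induces the nearest point projection $\pi_Y:X\to Y$, which is $1$-Lipschitz. If $\tilde x$ is normalised, $P_Y\tilde x$ is $\cosh d(x,Y)$ times a normalised lift of $\pi_Yx$. Hence for $y\in Y$,
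\begin{align}
\cosh d(x,y)&=\cosh d(x,Y)\,\cosh d(\pi_Yx,y),\label{pyth}\\
d(x,y)&\ge d(x,Y)+d(\pi_Yx,y)-2\log 2.\label{pyth2}
\end{align}

Let $(x,y)_w$ denote the Gromov product. Fix $\delta>0$ such that, in every CAT($-1$) space,
\begin{equation}\label{delta}
(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta,\qquad d(w,[x,y])\le(x,y)_w+\delta .
\end{equation}

\begin{lem}\label{broken}
Let $c\ge0$ and let $x_0,\dots,x_m\in X$ satisfy $(x_{j-1},x_{j+1})_{x_j}\le c$ and $d(x_{j-1},x_j)\ge4c+4\delta$ for all $j$. Then $d(x_0,x_m)\ge\frac12\sum_jd(x_{j-1},x_j)$, and $[x_0,x_m]$ lies within distance $c+3\delta$ of $\bigcup_j[x_{j-1},x_j]$.
\end{lem}
\begin{proof}
If $(x_0,x_j)_{x_{j-1}}\le c+\delta$, then $(x_0,x_{j-1})_{x_j}>c+2\delta$, and (\ref{delta}) gives $(x_0,x_{j+1})_{x_j}\le c+\delta$. By induction these inequalities hold for all $j$, which proves the first claim. By symmetry $(x_m,x_{j+1})_{x_j}>c+2\delta$, so $(x_0,x_m)_{x_j}\le c+2\delta$. Thus each $x_j$ is within $c+3\delta$ of $[x_0,x_m]$, and the second claim follows from the convexity of the metric.
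\end{proof}

\subsection{Convex cocompact representations}\label{ss:cc}

A representation of a finitely generated group $G$ in $\iso(X)$ is \emph{convex cocompact} if an orbit map $g\mapsto go$ is a quasi-isometric embedding. In that case $G$ is hyperbolic, the kernel is finite and the orbits are quasiconvex. The limit set $\Lambda G$ is identified with $\partial G$, and $Go\cup\Lambda G$ is compact. For the equivalence with the definition by a proper cocompact action on a convex set, see \cite[Theorem 1.1]{Xu} in the real case, and \cite[Proposition 7.7.2 and Section 12.2]{DSU} together with \cite[Subsection 3.3]{RS} in general. Only the definition above is used below. We write $\mathcal C$ for the class of groups that have a convex cocompact representation in some $X$.

Let $g$ be an element of infinite order in a hyperbolic group $G$, with fixed points $g_\pm\in\partial G$. The stabiliser $E(g)$ of $\{g_+,g_-\}$ is the maximal virtually cyclic subgroup containing $g$. Every element outside $E(g)$ sends $\{g_+,g_-\}$ to a disjoint pair. If $G$ is non-elementary and has no non-trivial finite normal subgroup, there is an element $g$ of infinite order with $E(g)=\langle g\rangle$ \cite[Section 3]{Ol}.

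A non-elementary hyperbolic group is generated by finitely many elements of infinite order. Indeed, given a generator $s$, choose $g$ with $sg_+\ne g_-$; then $sg^m$ has infinite order for large $m$.

\subsection{Deforming representations}\label{ss:def}

We need an explicit model of the deformation found by Monod \cite{Monod}, whose boundary version is studied in \cite{RS}. Fix $t\in(0,1)$ and put $c_k=|\binom tk|$. Then $c_k>0$, $\sum_{k\ge1}c_k=1$, and $c_k$ is comparable to $(1+k)^{-1-t}$. Let
\[L_t=\C\oplus\bigoplus_{k\ge1}\Sym^k\mathcal H,\qquad \varphi(z)=\bigoplus_{k\ge0}\sqrt{c_k}\,z^{\otimes k}\quad(\|z\|\le1),\]
and let $X_t$ be the hyperbolic space of $L_t$. The map $\varphi$ is continuous on the closed ball, the image of the open ball has dense span, and
\begin{equation}\label{kernel}
B(\varphi(z),\varphi(w))=(1-\langle z,w\rangle)^t .
\end{equation}

\begin{prop}\label{power}
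The map $f_t=[\varphi]:X\cup\partial X\to X_t\cup\partial X_t$ is equivariant for a homomorphism $\rho_t:\iso(X)\to\iso(X_t)$, and the following hold.
\begin{enumerate}
\item $\rho_t$ multiplies translation lengths by $t$. If $G$ acts convex cocompactly on $X$, it does so on $X_t$, with limit set $f_t(\Lambda G)$.
\item The vectors $\varphi(z)$, $\|z\|\le1$, are linearly independent.
\end{enumerate}
\end{prop}
\begin{proof}
A linear lift of $g\in\iso(X)$ sends $1\oplus z$ to $j(z)(1\oplus gz)$, where $j$ is continuous and nowhere zero. We have $j(z)\overline{j(w)}(1-\langle gz,gw\rangle)=1-\langle z,w\rangle$. Choose a continuous logarithm of $j$. On the open ball the logarithms of the two sides differ by a constant in $2\pi i\Z$, which is zero because it is real for $z=w$. So $\varphi(z)\mapsto j(z)^t\varphi(gz)$ preserves $B$, and (E) and (U) give $\rho_t$.

By (\ref{kernel}), $\cosh d(f_tx,f_ty)=(\cosh d(x,y))^t$, so $d(f_tx,f_ty)-t\,d(x,y)$ is bounded. This gives 1. Every polynomial in continuous linear forms on $\mathcal H$ is a linear function of $\varphi(z)$. Such polynomials take arbitrary values on a finite set, which gives 2.
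\end{proof}

\section{Gluing hyperbolic representations}

Subsection~\ref{ss:tight} introduces two conditions on the position of a hyperbolic subspace relative to a group. In Subsection~\ref{ss:comb} we show that they suffice to glue two convex cocompact representations. In Subsection~\ref{ss:hol} we verify them for deformations of subgroups of $\mathrm{SU}(1,n)$.

\subsection{Tight and separated subspaces}\label{ss:tight}

Let $A$ act convex cocompactly on $X$, and let $C<A$ be an infinite subgroup whose action is also convex cocompact. Let $Y\subset X$ be a $C$-invariant hyperbolic subspace and fix $o\in Y$. We call $Y$ \emph{tight} if
\[\partial Y\cap\Lambda A=\Lambda C.\]
We call $Y$ \emph{separated} if for every $a\in A\setminus C$ there is $\kappa=\kappa(a)>0$ such that
\begin{equation}\label{sep}
\|v-w\|_o\ge\kappa\|v\|_o\qquad\text{for all }v\in L_{aY},\ w\in L_Y .
\end{equation}
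In general $Y$ is not within bounded distance of $Co$. The next two lemmas show that the relevant projections to $Y$ are.

\begin{lem}\label{tight}
If $Y$ is tight, there is $c>0$ such that $d(\pi_Y(ao),o)\le c$ for every $a\in A$ with $d(ao,o)=d(ao,Co)$. In particular, $\pi_Y(Ao)$ lies within distance $c$ of $Co$.
\end{lem}
\begin{proof}
Suppose that points $x_n\in Ao$ satisfy $d(x_n,o)=d(x_n,Co)$ and $d(\pi_Yx_n,o)\to\infty$. Then $d(x_n,o)\to\infty$, and we may assume that $x_n\to\xi\in\Lambda A$. By (\ref{pyth2}),
\[(x_n,\pi_Yx_n)_o\ge d(\pi_Yx_n,o)-\log2\longrightarrow\infty .\]
So $\pi_Yx_n\to\xi$, and $\xi\in\partial Y\cap\Lambda A=\Lambda C$. The ray $[o,\xi)$ therefore stays within some distance $R$ of $Co$. Choose $y\in Co$ within $R$ of this ray, with $d(o,y)>2R+2$. For large $n$ the segment $[o,x_n]$ passes within $R+1$ of $y$, so $d(x_n,y)<d(x_n,o)$. This is a contradiction. The last claim follows because $\pi_Y$ commutes with $C$.
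\end{proof}

\begin{lem}\label{separated}
If $Y$ is tight and separated, there are $\varepsilon,c'>0$ such that, for every $a\in A\setminus C$, we have $d(Y,aY)\ge\varepsilon$ and $\pi_Y(aY)$ lies within distance $c'$ of $Co$.
\end{lem}
\begin{proof}
Both claims depend only on $CaC$, so we assume that $a$ minimises $d(o,ao)$ in its double coset. Then Lemma~\ref{tight} applies to $a$ and to $a^{-1}$. Put $b=c+\log2$. By (\ref{pyth2}), for $y\in Y$ and $y'\in aY$,
\[(y,ao)_o\le b,\qquad (y',o)_{ao}\le b .\]
The second inequality says that $(y',ao)_o\ge d(o,ao)-b$. In particular $d(o,y')\ge d(o,ao)-b$.

Suppose first that $d(o,ao)\ge3b+2\delta+1$. Then (\ref{delta}) gives $(y,y')_o\le b+\delta$, that is,
\[d(y,y')\ge d(o,y)+d(o,y')-2b-2\delta .\]
Hence $d(y,y')\ge1$. If $y=\pi_Yy'$, then $d(y,y')\le d(o,y')$, and so $d(o,y)\le2b+2\delta$.

Only finitely many $a$ remain. For each of them, apply (\ref{sep}) to a normalised lift $v$ of $y'\in aY$ and to $w=P_Yv$. We have $\|v-w\|_o=\sinh d(y',Y)$ and $\|v\|_o\ge\cosh d(y',o)$. Thus
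\[\sinh d(y',Y)\ge\kappa\cosh d(y',o)\ge\kappa ,\]
and (\ref{pyth}) gives $\cosh d(\pi_Yy',o)\le1/\kappa$.
\end{proof}

\subsection{A combination theorem}\label{ss:comb}

\begin{teo}\label{combination}
For $i=1,2$, let $A_i$ act convex cocompactly on $X_i$. Let $C$ be a common infinite subgroup acting convex cocompactly on both spaces, and let $Y_i\subset X_i$ be tight $C$-invariant hyperbolic subspaces. Suppose that $Y_1$ is separated and that there is a $C$-equivariant holomorphic isometry $Y_1\to Y_2$. Then $G=A_1*_CA_2$ acts convex cocompactly on a hyperbolic space $X$ that contains $X_i$ as an $A_i$-invariant hyperbolic subspace, with its given action.
\end{teo}
\begin{proof}
Identify $Y_1$ and $Y_2$ with one space $Y$, and let $\mathcal T$ be the Bass--Serre tree of $G$. To a vertex $v=gA_i$ attach the copy $X_v=gA_i\times_{A_i}X_i$ of $X_i$. To an edge $e=gC$ attach the copy $Y_e=gC\times_CY$ of $Y$. It is a hyperbolic subspace of $X_v$ for both ends $v$ of $e$. The group $G$ permutes these spaces by holomorphic isometries compatible with the inclusions. Write $L_v$ and $L_e$ for the underlying vector spaces.

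\smallskip\noindent\emph{The space.} Fix a root $v_0$. For $v\ne v_0$, let $e(v)$ be the first edge from $v$ towards $v_0$, and let $N_v$ be the orthogonal complement of $L_{e(v)}$ in $L_v$. The $N_v$ are negative definite, so the completed orthogonal sum
\[L=L_{v_0}\oplus\bigoplus_{v\ne v_0}N_v\]
defines a hyperbolic space $X$. Embed $L_v=L_{e(v)}\oplus N_v$ in $L$ by induction on the distance to $v_0$: use a linear lift of the gluing isometry to identify $L_{e(v)}$ with its copy in the preceding vertex space. In this way all the $X_v$ and $Y_e$ become hyperbolic subspaces of $X$. Write $P_e$ and $\pi_e$ for the projections associated to $Y_e$.

Let $e$ be an edge, and let $\mathcal T'$ be the component of $\mathcal T\setminus e$ that does not contain $v_0$. If $w\in\mathcal T'$, then $L_w\subset L_e\oplus\bigoplus_{u\in\mathcal T'}N_u$. If $v\notin\mathcal T'$, then $L_v$ is orthogonal to all these $N_u$, and so is $L_e$. Hence $B(x,y)=B(x,P_ey)=B(P_ex,y)$ for $x\in L_v$ and $y\in L_w$. By iteration, if $e_1,\dots,e_m$ are the successive edges from any vertex $v$ to any vertex $w$, then
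\begin{equation}\label{markov}
B(x,y)=B(P_{e_m}\cdots P_{e_1}x,\,y)\qquad(x\in L_v,\ y\in L_w).
\end{equation}
Each operation on the right takes place inside a single vertex space.

\smallskip\noindent\emph{The action.} Let $g\in G$, and choose linear lifts $g_v:L_v\to L_{gv}$ of the given isometries. By (U), the lifts at the two ends of $e$ agree on $L_e$ up to a scalar of modulus one. As $\mathcal T$ is a tree, we can rescale them successively so that they agree on every $L_e$. By (\ref{markov}), $B(g_vx,g_wy)=B(x,y)$ for all $x\in L_v$ and $y\in L_w$. By (E) and (U), there is a unique element of $\iso(X)$ extending all the maps $X_v\to X_{gv}$. Uniqueness shows that this defines an action of $G$.

\smallskip\noindent\emph{The orbits.} Let $e_0$ be the edge $C$ and fix $o\in Y_{e_0}$. For $e=hC$ put $O_e=hCo$. Given $g\in G$, let $e_0,e_1,\dots,e_m=ge_0$ be the edges of the shortest path containing $e_0$ and $ge_0$. Let $v_i$ be the common vertex of $e_{i-1}$ and $e_i$. The $v_i$ are alternately cosets of $A_1$ and of $A_2$. Put
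\[x_0=o,\qquad x_i=\pi_{e_i}x_{i-1}\ \ (1\le i\le m),\qquad x_{m+1}=go,\qquad d_i=d(x_{i-1},x_i).\]
By (\ref{markov}),
\begin{equation}\label{product}
\cosh d(o,go)=\prod_{i=1}^{m+1}\cosh d_i .
\end{equation}

Let $\varepsilon,c'$ be given by Lemma~\ref{separated} for $A_1$, and let $c$ be given by Lemma~\ref{tight} for $A_2$. If $v_i$ is a coset of $A_1$, then $d_i\ge\varepsilon$ and $d(x_i,O_{e_i})\le c'$, whatever the position of $x_{i-1}$ in $Y_{e_{i-1}}$. If $v_i$ is a coset of $A_2$, then either $i=1$ or the previous case applies to $i-1$. So $d(x_{i-1},O_{e_{i-1}})\le c'$, and therefore $d(x_i,O_{e_i})\le c+c'$.

We can thus choose $g_0=1,g_1,\dots,g_m,g_{m+1}=g$ with $d(x_i,g_io)\le c+c'$, and with $e_i=g_iC$ for $i\le m$. Each $g_{i-1}^{-1}g_i$ belongs to $A_1$ or $A_2$ and moves $o$ by at most $d_i+2c+2c'$. Since both factors act convex cocompactly, the word length of $g$ satisfies
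\[|g|\le\lambda\sum_{i=1}^{m+1}(d_i+1)\]
for some $\lambda$ independent of $g$. On the other hand, (\ref{product}) gives
\[d(o,go)\ge\lfloor m/2\rfloor\log\cosh\varepsilon\qquad\text{and}\qquad d(o,go)\ge\sum_{i=1}^{m+1}d_i-(m+1)\log2 .\]
So $m$, then $\sum d_i$, and finally $|g|$ are bounded by affine functions of $d(o,go)$. Orbit maps are always Lipschitz, and the proof is complete.
\end{proof}

\begin{cor}\label{cyclic}
Let $A_1,A_2\in\mathcal C$ and let $C$ be a common infinite virtually cyclic subgroup that is maximal virtually cyclic in $A_1$. Then $A_1*_CA_2\in\mathcal C$, and both factors are quasiconvex in it.
\end{cor}
\begin{proof}
Deform the two representations with parameters $t_1,t_2\in(0,1)$, chosen so that some element of infinite order of $C$ has the same translation length in both. Let $Y_i$ be the complex geodesic spanned by the two limit points of $C$ in the $i$-th deformed space. By part 2 of Proposition~\ref{power}, $\partial Y_i$ contains no third point of $\Lambda A_i$, so $Y_i$ is tight. For $a\in A_1\setminus C$ the pairs $\Lambda C$ and $a\Lambda C$ are disjoint. By the same proposition, the planes $L_{Y_1}$ and $L_{aY_1}$ meet only at $0$. So $Y_1$ is separated.

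On each of its two axes, $C$ acts properly through its quotient by the maximal finite normal subgroup, which is infinite cyclic or infinite dihedral. The translation lengths agree, so the axes are equivariantly isometric. An isometry between geodesics of $\Hy^1_\C$ extends uniquely to a holomorphic isometry. This gives an equivariant holomorphic isometry $Y_1\to Y_2$, and Theorem~\ref{combination} applies. The factors act convex cocompactly on the resulting space, so they are undistorted and hence quasiconvex.
\end{proof}

\subsection{Holomorphic functions vanishing on a limit set}\label{ss:hol}

Let $2\le n<\infty$ and identify $\Hy^n_\C$ with the unit ball $\Ba\subset\C^n$. Linear functionals on $L_t$ correspond, through $\varphi$, to holomorphic functions on $\Ba$. To control the closed span of a deformed limit set, we therefore need holomorphic functions that vanish on the limit set and are regular enough at the boundary.

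Regard a homogeneous polynomial $F_l$ of degree $l$ as a linear form on $\Sym^l\C^n$, and let $\|F_l\|$ be its norm. This is the Drury--Arveson norm: the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!/|\alpha|!$. It is submultiplicative and dominates the supremum norm on $\overline\Ba$. For the invariant probability measure on the sphere,
\begin{equation}\label{DA}
\|F_l\|^2=\binom{l+n-1}{n-1}\int_{\partial\Ba}|F_l|^2\le(1+l)^{n-1}\sup_{\overline\Ba}|F_l|^2 .
\end{equation}
Let $\mathcal A$ be the set of series $F=\sum_lF_l$ with $\sum_l(1+l)\|F_l\|<\infty$. With this sum as norm, it is a commutative unital Banach algebra of continuous functions on $\overline\Ba$.

\begin{lem}\label{algebra}
The following hold.
\begin{enumerate}
\item A holomorphic function on $\Ba$ with bounded derivatives up to order $n+2$ belongs to $\mathcal A$.
\item If two ideals of $\mathcal A$ have no common zero in $\overline\Ba$, their sum is $\mathcal A$.
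\item For $F\in\mathcal A$ and $t\in(0,1)$ there is a bounded operator $R_F$ on $L_t$ with $R_F\varphi(z)=F(z)\varphi(z)$ for all $z\in\overline\Ba$.
\end{enumerate}
\end{lem}
\begin{proof}
For 1., Cauchy's estimates on the discs through the origin give $\sup|F_l|=O(l^{-n-2})$, and we apply (\ref{DA}).

For 2., it is enough to show that every character of $\mathcal A$ is an evaluation on $\overline\Ba$. On polynomials, which are dense, a character is the evaluation at some $\zeta\in\C^n$. Applying it to $\langle\,\cdot\,,\zeta\rangle^l$ gives $\|\zeta\|^{2l}\le(1+l)\|\zeta\|^l$ for all $l$. So $\|\zeta\|\le1$.

For 3., let $R_{F_l}$ vanish in degrees less than $l$, and let it send $\Sym^{l+k}\C^n\subset\Sym^l\C^n\otimes\Sym^k\C^n$ to $\Sym^k\C^n$ by $(c_k/c_{k+l})^{1/2}F_l\otimes\mathrm{Id}$. Then $R_{F_l}\varphi(z)=F_l(z)\varphi(z)$. The quotient $c_k/c_{k+l}$ is $O((1+l)^2)$ uniformly in $k$. So $R_F=\sum_lR_{F_l}$ converges in operator norm.
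\end{proof}

Let $K<\mathrm{SU}(1,n)$ be infinite, torsion-free and convex cocompact, with $\Lambda K\ne\partial\Ba$. Denote by $Z_K\subset\Ba$ the preimage of the union of all compact irreducible analytic subsets of positive dimension of $K\backslash\Ba$.

We use the following theorem of Grauert \cite{Gr1,Gr2}. Let $D$ be a relatively compact domain with smooth strongly pseudoconvex boundary in a complex manifold. Then the union $\mathcal E$ of its compact irreducible analytic subsets of positive dimension is compact and analytic. There is a proper holomorphic surjection from $D$ to a normal Stein space that contracts $\mathcal E$ to finitely many points and is an isomorphism elsewhere. If $\dim D=2$, the components of $\mathcal E$ have negative definite intersection matrix \cite[III.2]{BHPV}. For earlier applications of this theorem to ball quotients, see \cite{DK1,Sarem}.

\begin{prop}\label{vanishing}
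For every $z_0\in\overline\Ba\setminus(\Lambda K\cup Z_K)$ there is $F\in\mathcal A$ that vanishes on $\Lambda K$ and not at $z_0$. If $n=2$, the classes of the compact irreducible curves of $K\backslash\Ba$ are linearly independent in $H_2(K;\Q)$.
\end{prop}
\begin{proof}
Let $\Omega\subset\mathbf P(\C^{n+1})$ be the complement of the union of the hyperplanes $\xi^\perp$, $\xi\in\Lambda K$. It is open and $K$-invariant, and it contains $\overline\Ba\setminus\Lambda K$. By the Cartan decomposition, any sequence of distinct $g_j\in K$ has a subsequence along which $g_j/\|g_j\|$ converges to an operator with image $\xi_+$ and kernel $\xi_-^\perp$, where $\xi_\pm=\lim g_j^{\pm1}0\in\Lambda K$. This has two consequences. First, $K$ acts properly discontinuously on $\Omega$, and hence freely. Second, for each compact $S\subset\Omega$ there is $c_S>0$ such that
\begin{equation}\label{expansion}
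\|gv\|\ge c_S\|g\|\|v\|\qquad(g\in K,\ [v]\in S).
\end{equation}

The quotient $K\backslash(\overline\Ba\setminus\Lambda K)$ is compact \cite{Bow}. So $D=K\backslash\Ba$ is a relatively compact strongly pseudoconvex domain in the manifold $K\backslash\Omega$. For $n=2$, the second claim now follows from negative definiteness, because $D$ is a classifying space for $K$.

Choose a defining function $\psi$ of $D$ that is strictly plurisubharmonic near $\partial D$. For small $\eta>0$, the domain $D'=\{\psi<\eta\}$ is again relatively compact and strongly pseudoconvex. By the maximum principle, its set $\mathcal E$ is contained in $D$. Thus the image of $z_0$ lies in $D'\setminus\mathcal E$.

Put $k=2(n+2)$. The line bundle $\mathcal O(k)$ on projective space descends to $K\backslash\Omega$. The direct image of its restriction to $D'$ under the contraction of $\mathcal E$ is a coherent sheaf on a Stein space. By Cartan's Theorem A, the bundle has a section over $D'$ that does not vanish at the image of $z_0$. This section is a $K$-invariant holomorphic function $\tilde F$, homogeneous of degree $k$, on the cone over a neighbourhood of $\overline\Ba\setminus\Lambda K$. Put $F(z)=\tilde F(1\oplus z)$, so that $F(z_0)\ne0$.

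Choose a compact $S$ with $KS=\overline\Ba\setminus\Lambda K$. For $z\in\overline\Ba\setminus\Lambda K$, write $1\oplus z=gv$ with $g\in K$ and $[v]\in S$. By (\ref{expansion}), $\|v\|=O(\|g\|^{-1})$. We have $\tilde F=\tilde F\circ g^{-1}$ and $\|g^{-1}\|=\|g\|$. Hence, by homogeneity, the derivatives of order $j\le n+2$ satisfy
\[\|\tilde F^{(j)}(1\oplus z)\|\le\|g\|^j\,\|\tilde F^{(j)}(v)\|=O\big(\|g\|^j\|v\|^{k-j}\big)=O\big(\|g\|^{2j-k}\big),\]
uniformly in $z$. They are bounded, so $F\in\mathcal A$ by Lemma~\ref{algebra}. As $z$ approaches $\Lambda K$ we have $\|g\|\to\infty$, and the case $j=0$ shows that $F$ vanishes on $\Lambda K$.
\end{proof}

\begin{teo}\label{transversality}
Let $\Gamma<\mathrm{SU}(1,n)$ be torsion-free and convex cocompact, and let $K$ be an infinite proper convex cocompact subgroup. Suppose that for every $a\in\Gamma\setminus K$,
\[a\Lambda K\cap\Lambda K=\emptyset\qquad\text{and}\qquad aZ_K\cap Z_K=\emptyset .\]
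Then for every $t\in(0,1)$ the hyperbolic subspace $Y$ spanned by $f_t(\Lambda K)$ is tight and separated for $\rho_t|_\Gamma$. In particular $\Gamma*_K\Gamma\in\mathcal C$, and $\Gamma*_K(V\rtimes K)\in\mathcal C$ for every finite group $V$ on which $K$ acts by automorphisms.
\end{teo}
\begin{proof}
The space $L_Y$ is the closed span of $\varphi(\Lambda K)$. If $F\in\mathcal A$ vanishes on $\Lambda K$, then $R_F$ vanishes on $L_Y$. For $\xi\in\partial\Ba\setminus\Lambda K$, Proposition~\ref{vanishing} gives such an $F$ with $R_F\varphi(\xi)\ne0$. So $\varphi(\xi)\notin L_Y$, and $Y$ is tight.

Let $a\in\Gamma\setminus K$, and consider the ideals of functions in $\mathcal A$ vanishing on $\Lambda K$ and on $a\Lambda K$. By Proposition~\ref{vanishing} for $K$ and $aKa^{-1}$, they have no common zero. By Lemma~\ref{algebra}, some $F\in\mathcal A$ equals $0$ on $\Lambda K$ and $1$ on $a\Lambda K$. Then $R_F$ is zero on $L_Y$ and the identity on $L_{aY}$. For $v\in L_{aY}$ and $w\in L_Y$ we get $v=R_F(v-w)$, which proves (\ref{sep}).

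The last claims follow from Theorem~\ref{combination}. For the second amalgam, take $X_2=Y_2=Y$ and let $V\rtimes K$ act through its quotient $K$.
\end{proof}

\section{Groups without finite quotients}

In Subsection~\ref{ss:triangle} we construct a pair $K<\Gamma$ to which Theorem~\ref{transversality} applies. In Subsection~\ref{ss:galois} we show that one of the resulting amalgams is not residually finite. The results of the introduction are deduced in Subsection~\ref{ss:proof}.

\subsection{A triangle of curves}\label{ss:triangle}

Let $\zeta=e^{i\pi/4}$ and $\mathfrak o=\Z[\zeta]$, and let $e_0,e_1,e_2$ be the standard basis of $\C^3$. Indices are taken modulo $3$. Consider the Hermitian form
\[h(x,y)=\sum_ix_i\overline{y_i}-(\sqrt2-1)\Big(\sum_ix_i\Big)\Big(\sum_i\overline{y_i}\Big).\]
Its eigenvalues are $1$, $1$ and $4-3\sqrt2<0$, so $B=-h$ defines a copy $\Ba$ of $\Hy^2_\C$. Under the embeddings of $\Q(\zeta)$ that change the sign of $\sqrt2$, the form becomes positive definite. Hence $h$ has no non-zero isotropic vector over $\Q(\zeta)$, and $\mathrm{SU}(h)\cap\mathrm{SL}_3(\mathfrak o)$ is a cocompact lattice in $\mathrm{SU}(1,2)$ \cite{BHC}. For an integer $N\ge3$, let $\Gamma(N)$ be its torsion-free subgroup of matrices congruent to the identity modulo $N$.

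We have $h(e_i,e_i)=2-\sqrt2>0$, so $e_i^\perp$ defines a complex geodesic $\ell_i\subset\Ba$. For $i\ne j$, the Gram determinant of $e_i,e_j$ is $3-2\sqrt2$. It is positive, so $\ell_i$ and $\ell_j$ meet at a point of $\Ba$ and have disjoint boundaries. The three points $p_i=\ell_{i-1}\cap\ell_i$ are distinct. Put
\[H_i=\{g\in\Gamma(N)\mid ge_i=e_i\}.\]

The form was chosen so that these Gram determinants are units of $\mathfrak o$. This rules out any further intersection between the images of the $\ell_i$ in $\Gamma(N)\backslash\Ba$. The first step of the proof is a classical congruence argument; compare \cite{MR}.

\begin{lem}\label{congruence}
Let $r\ge0$. If $N$ is large enough, every $g\in\Gamma(N)$ with $d(\ell_i,g\ell_j)\le r$ belongs to $H_iH_j$.
\end{lem}
\begin{proof}
Put $e_j'=ge_j$. The number $\alpha=h(e_j',e_i)-h(e_j,e_i)$ lies in $N\mathfrak o$. Its conjugates are bounded independently of $g$ and $N$. At the embeddings where $h$ is definite, this is the Cauchy--Schwarz inequality. At the other two, apply (\ref{norms}) to points of $\ell_i$ and $g\ell_j$ at distance at most $r+1$; this gives $|h(e_j',e_i)|\le e^{r+1}(2-\sqrt2)$. A non-zero element of $N\mathfrak o$ has a conjugate of modulus at least $N$. So $\alpha=0$ when $N$ is large.

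If $i=j$, then $e_i'-e_i$ is isotropic, hence zero, and $g\in H_i$.

Let $i\ne j$. The pairs $(e_i,e_j)$ and $(e_i,e_j')$ have the same Gram matrix. By Witt's theorem, some unitary transformation $u$ defined over $\Q(\zeta)$ sends the first pair to the second. Rescaling it on the orthogonal line, we may assume $\det u=1$. We claim that $u\in\Gamma(N)$.

The common Gram matrix is invertible over $\mathfrak o$, so each pair spans an orthogonal direct summand of $\mathfrak o^3$. Let $w,w'\in\mathfrak o^3$ be the projections of the third basis vector to the two orthogonal complements. Then $(e_i,e_j,w)$ is a basis of $\mathfrak o^3$ of determinant $\pm1$, and $w'\equiv w\pmod N$. The complement of $(e_i,e_j')$ in $\mathfrak o^3$ is $\mathfrak a\cdot uw$ for some fractional ideal $\mathfrak a$. As $\det(e_i,e_j',uw)=\pm1$, we get $\mathfrak a=\mathfrak o$, and so $uw\in\mathfrak o^3$. Moreover $w'=\theta\,uw$, where
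\[\theta=\det(e_i,e_j',w')/\det(e_i,e_j,w)\equiv1\pmod N .\]
Thus $uw\equiv w'\equiv w\pmod N$, which proves the claim. Now $u\in H_i$ and $u^{-1}g\in H_j$.
\end{proof}

\begin{prop}\label{triangle}
If $N$ is large enough, the groups $\Gamma=\Gamma(N)$ and $K=\langle H_0,H_1,H_2\rangle$ have the following properties.
\begin{enumerate}
\item Each $C_i=H_i\backslash\ell_i$ is a compact Riemann surface of genus at least $2$, and $p_0,p_1$ have distinct images in $C_0$.
\item $K=H_0*H_1*H_2$.
\item The pair $K<\Gamma$ satisfies the hypotheses of Theorem~\ref{transversality}.
\end{enumerate}
\end{prop}
\begin{proof}
Let $o=p_0$ and $R=d(o,\ell_1)$. The closed $R$-neighbourhood $U_i$ of $\ell_i$ is convex, is $H_i$-invariant and contains $o$. The boundaries of the $\ell_i$ are disjoint, so there is $c$ with $(x,y)_o\le c$ whenever $x\in U_i$, $y\in U_j$ and $i\ne j$. Put $r_0=R+c+3\delta$. These constants do not depend on $N$. Take $N$ so large that Lemma~\ref{congruence} holds with $r=2r_0+2$, and that every non-trivial element of $\Gamma$ moves $o$ by more than $4c+4\delta+d(p_0,p_1)$.

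By the lemma, $H_i$ is the stabiliser of $\ell_i$, and distinct translates of $\ell_i$ are at distance more than $r$. Since $\Gamma$ is cocompact and acts freely, $C_i$ is a compact hyperbolic surface. The choice of $N$ gives the rest of 1.

Let $k=h_1\cdots h_m$ be a non-empty reduced word in the groups $H_i$. Lemma~\ref{broken} applies to the points $x_j=h_1\cdots h_jo$, and gives $d(o,ko)\ge\frac12\sum_jd(o,h_jo)$. This proves 2. Since the $H_i$ are convex cocompact, it also shows that $K$ is. We have $K\ne\Gamma$, because $\Gamma$ is one-ended.

Put $T=K(\ell_0\cup\ell_1\cup\ell_2)$. By Lemma~\ref{congruence},
\begin{equation}\label{far}
d(T,aT)\ge2r_0+2\qquad(a\in\Gamma\setminus K).
\end{equation}
By Lemma~\ref{broken}, the segments $[o,ko]$ with $k\in K$ lie within $r_0$ of $T$. So do the rays $[o,\xi)$ with $\xi\in\Lambda K$. If $\xi\in\Lambda K\cap a\Lambda K$, the rays $[o,\xi)$ and $[ao,\xi)$ come arbitrarily close, and $d(T,aT)\le2r_0$. Thus $a\Lambda K\cap\Lambda K=\emptyset$ for $a\notin K$. In particular $\Lambda K\ne\partial\Ba$.

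In view of (\ref{far}), it remains to show that $Z_K=T$. The images of the $C_i$ in $K\backslash\Ba$ are compact irreducible curves. They are distinct, since $g\ell_j=\ell_i$ with $g\in\Gamma$ forces $g\in H_iH_j$, and then $\ell_j=\ell_i$. By 2., the space $H_2(K;\Q)$ has dimension $3$. By Proposition~\ref{vanishing}, there is no other compact curve.
\end{proof}

From now on, $N$, $\Gamma$ and $K$ are fixed as in this proposition.

\subsection{A profinite relation}\label{ss:galois}

The groups $H_i$ satisfy no relation in $\Gamma$, but they satisfy one in the profinite completion $\widehat\Gamma$. It is obtained by conjugating the triangle $p_0p_1p_2$ by a Galois automorphism. That conjugation respects profinite fundamental groups but not discrete ones goes back to Serre \cite{Serre}. The use of the Mordell--Weil theorem below is Grothendieck's argument for the injectivity in his section conjecture \cite{Letter}.

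We recall the facts needed from \cite[Expos\'es V, X and XII]{SGA} and \cite[Section 10]{Del}. Let $k\subset\C$ be a field, $\bar k$ its algebraic closure in $\C$, and $U$ a smooth projective geometrically connected variety over $k$. For $x,y\in U(k)$, an \emph{\'etale path} from $x$ to $y$ is an isomorphism between the fibre functors at $x$ and at $y$ on the finite \'etale covers of $U_{\bar k}$. We compose paths from left to right. A homotopy class of paths in $U(\C)$ defines an \'etale path, and the \'etale loops at $x$ form the profinite completion of $\pi_1(U(\C),x)$. The group $\mathrm{Gal}(\bar k/k)$ acts on the \'etale paths from $x$ to $y$, compatibly with composition and with morphisms defined over $k$. On a cover defined over $k$, if $\gamma$ carries $x'$ to $y'$, then $\sigma\gamma$ carries $\sigma x'$ to $\sigma y'$.

\begin{lem}\label{galois}
The homomorphism $\widehat K\to\widehat\Gamma$ is not injective.
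\end{lem}
\begin{proof}
The surface $M=\Gamma\backslash\Ba$ is projective by Kodaira's theorem, and the natural maps $\iota_i:C_i\to M$ are algebraic. Let $a_i,b_i\in C_i$ be the images of $p_i,p_{i+1}$. Let $\gamma_i$ be the image in $C_i$ of the segment $[p_i,p_{i+1}]\subset\ell_i$. As $\Ba$ is simply connected,
\begin{equation}\label{loop}
\iota_0(\gamma_0)\,\iota_1(\gamma_1)\,\iota_2(\gamma_2)=1 .
\end{equation}
Choose a finitely generated field $k\subset\C$ over which $M$ and all the $C_i,\iota_i,a_i,b_i$ are defined.

We claim that $\sigma\gamma_0\ne\gamma_0$ for some $\sigma\in\mathrm{Gal}(\bar k/k)$. Embed $C_0$ in its Jacobian $J$, sending $a_0$ to $0$. Since $a_0\ne b_0$, the image $b\in J(k)$ of $b_0$ is not zero. For each $m\ge1$, multiplication by $m$ is an \'etale cover of $J$ defined over $k$. In this cover, the image of $\gamma_0$ carries $0$ to a point $b^{(m)}$ with $mb^{(m)}=b$. If $\gamma_0$ were Galois invariant, every $b^{(m)}$ would lie in $J(k)$. This is impossible, because $J(k)$ is finitely generated by the Mordell--Weil theorem for finitely generated fields \cite{LN}.

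Fix such a $\sigma$ and write $\sigma\gamma_i=u_i\gamma_i$, where $u_i$ is an \'etale loop at $a_i$ and $u_0\ne1$. Put $\beta_i=\iota_i(\gamma_i)$. Applying $\sigma$ to (\ref{loop}), and then using (\ref{loop}) to eliminate $\beta_2$, we get
\[\iota_0(u_0)\cdot\beta_0\,\iota_1(u_1)\,\beta_0^{-1}\cdot(\beta_0\beta_1)\,\iota_2(u_2)\,(\beta_0\beta_1)^{-1}=1 .\]
Use $p_0$ to identify $\pi_1(M,\iota_0a_0)$ with $\Gamma$, and $p_i$ to identify $\pi_1(C_i,a_i)$ with $H_i$. The three factors above are then the images of $u_i\in\widehat H_i$ under the maps induced by the inclusions $H_i<\Gamma$. Thus $u_0u_1u_2\in\widehat K$ has trivial image in $\widehat\Gamma$. It is not trivial in $\widehat K$, because the retraction $H_0*H_1*H_2\to H_0$ sends it to $u_0$.
\end{proof}

The next construction is a variant of doubling a group along a non-separable subgroup \cite{LoNi}.

\begin{prop}\label{seed}
There is a non-elementary group $G_0\in\mathcal C$, without non-trivial finite normal subgroups, and an element $v\in G_0$ of order $2$ whose image in every finite quotient of $G_0$ is trivial.
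\end{prop}
\begin{proof}
Let $u\ne1$ lie in the kernel of $\widehat K\to\widehat\Gamma$. Choose a homomorphism $\phi$ from $K$ to a finite group $\Sigma$ whose extension to $\widehat K$ sends $u$ to some $s\ne1$. Let $V$ be the vector space over $\Z/2$ with basis $(\epsilon_x)_{x\in\Sigma}$, on which $K$ acts by $k\cdot\epsilon_x=\epsilon_{\phi(k)x}$. Put
\[G_0=\Gamma*_K(V\rtimes K),\qquad v=\epsilon_1+\epsilon_s .\]
By Proposition~\ref{triangle} and Theorem~\ref{transversality}, $G_0\in\mathcal C$. A finite normal subgroup of a non-trivial amalgam fixes the whole Bass--Serre tree, so it lies in the edge group. Here the edge group is torsion-free.

Let $\psi$ be a homomorphism from $G_0$ to a finite group. The extension of $\psi|_K$ to $\widehat K$ factors through $\widehat\Gamma$, so the extension of $(\phi,\psi|_K)$ sends $u$ to $(s,1)$. As $K$ is dense in $\widehat K$, some $k\in K$ has $\phi(k)=s$ and $\psi(k)=1$. Then $\psi(\epsilon_s)=\psi(k\epsilon_1k^{-1})=\psi(\epsilon_1)$, and $\psi(v)=1$.
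\end{proof}

\subsection{Proof of the theorem and consequences}\label{ss:proof}

The known passage from a non-residually finite hyperbolic group to one without finite quotients \cite{KW} uses quotients, over which we have no control in $\mathcal C$. We use amalgams instead, in the spirit of Higman \cite{Higman}.

Let $W\in\mathcal C$ be the group generated by the reflections in the sides of a triangle of $\Hy^2_\R$ with all angles $\pi/5$. It has no non-trivial finite normal subgroup, so it contains an element $w$ of infinite order with $E(w)=\langle w\rangle$.

\begin{lem}\label{coxeter}
The group $W$ is the normal closure of each of its involutions. It contains involutions $x,y$ such that $\langle x,y\rangle$ is infinite dihedral and maximal virtually cyclic.
\end{lem}
\begin{proof}
Every finite subgroup of $W$ is conjugate into a vertex stabiliser, which is dihedral of order $10$. So all involutions are reflections, and all are conjugate. This proves the first claim. Let $g$ be a product of two reflections that has infinite order. The reflection in the axis of $g$ is not in $W$, since its product with either factor of $g$ would be a half-turn. Hence $E(g)$ acts faithfully on the axis. It contains a translation and a reflection of the axis, so it is infinite dihedral.
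\end{proof}

\begin{prop}\label{noquotients}
Every $A\in\mathcal C$ is a quasiconvex subgroup of a non-elementary group $Q\in\mathcal C$ that has no non-trivial finite quotient and no non-trivial finite normal subgroup.
\end{prop}
\begin{proof}
If $A$ is finite, replace it by $A\times\Z$. Choose $a\in A$ of infinite order, and $g\in G_0$ of infinite order with $E(g)=\langle g\rangle$. By Corollary~\ref{cyclic}, $Q_0=G_0*_{g=a}A$ belongs to $\mathcal C$. Let $g_1,\dots,g_m$ be generators of $Q_0$ of infinite order.

For $j=1,\dots,m$, take two copies $W_j,W_j'$ of $W$. Let $w_j\in W_j$ and $x_j,y_j\in W_j'$ be the copies of $w,x,y$, and let $r_j\in W_j$ be a reflection. First form
\[Q_j'=Q_{j-1}*_{g_j=w_j}W_j .\]
The involutions $v$ and $r_j$ lie in different factors and outside the edge group, so they generate an infinite dihedral group. We can therefore form
\[Q_j=Q_j'*_{v=x_j,\ r_j=y_j}W_j' .\]
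In both steps the edge group is maximal virtually cyclic in the new factor. By Corollary~\ref{cyclic}, $Q=Q_m$ belongs to $\mathcal C$ and contains $A$ as a quasiconvex subgroup. A finite normal subgroup of $Q$ lies in the last edge group, hence is normal in $W_m'$, hence is trivial.

Consider a homomorphism from $Q$ to a finite group. It kills $v=x_j$ by Proposition~\ref{seed}, so it kills $W_j'$ by Lemma~\ref{coxeter}. It then kills $r_j=y_j$, hence $W_j$, hence $g_j=w_j$. The $g_j$, $W_j$ and $W_j'$ generate $Q$, so the homomorphism is trivial.
\end{proof}

\begin{proof}[Proof of the theorem]
Let $Q$ be given by Proposition~\ref{noquotients}, and choose $q\in Q$ of infinite order with $E(q)=\langle q\rangle$. Write $\Delta=\langle S\mid R_1,\dots,R_m\rangle$, with $S$ finite and each $R_j$ non-trivial in the free group $F(S)$. By adding generators together with relations that kill them, we may assume $|S|\ge2$ and $m\ge1$.

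The group $F(S)$ belongs to $\mathcal C$, as a Schottky group. For each $j$ in turn, amalgamate a new copy of $Q$ by identifying its element $q$ with $R_j$. Let $G$ be the result. By Corollary~\ref{cyclic}, $G\in\mathcal C$ and $A$ is quasiconvex in $G$. The last edge group is torsion-free, so $G$ has no non-trivial finite normal subgroup. Its convex cocompact representation is therefore faithful.

The quotient of $G$ by the normal closure of the copies of $Q$ is $\Delta$. Every homomorphism from $Q$ to a finite group is trivial. So is every homomorphism from $Q$ to $\mathrm{GL}_d(k)$, since finitely generated linear groups are residually finite by Malcev's theorem. This proves 3. In particular $G$ is not linear, so the space on which it acts is infinite-dimensional. All our constructions preserve separability, so this space is $\Hy^\infty_\C$.
\end{proof}

\begin{proof}[Proof of the corollary]
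Take $\Delta$ trivial. The distance of $\Hy^n_\C$ is a kernel of negative type \cite{FH}. Every finite subset of $\Hy^\infty_\C$ lies in some $\Hy^n_\C$, so the same holds for $\Hy^\infty_\C$. Thus $g\mapsto d(o,go)$ is a proper function of negative type on $G$, which is the Haagerup property.
\end{proof}

We end by noting that the existence of finite-dimensional representations cannot be decided within $\mathcal C$.

\begin{cor}
No algorithm decides, given a finite presentation of a convex cocompact subgroup of $\iso(\Hy^\infty_\C)$, whether the group has a non-trivial finite-dimensional linear representation.
\end{cor}
\begin{proof}
Fix a finite presentation of one group $Q$ and a word for $q$. The construction above computes a presentation of $G$ from one of $\Delta$. By Malcev's theorem, $G$ has a non-trivial finite-dimensional representation exactly when $\Delta$ has a non-trivial finite quotient. This is undecidable by Bridson \& Wilton \cite{BW}.
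\end{proof}

\end{document}
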